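\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\title{Strict convexity of the limit shape in sparse long-range percolation models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study long-range percolation on $\Z^d$, $d\ge2$, in which nearest neighbors are always joined and distant sites $x,y$ are joined with probability of order $|x-y|^{-s}$. For $s>2d$ the graph distance is asymptotic to a norm. We show, for every such $d$ and $s$, that the unit ball of this norm is strictly convex, with a modulus of power type, and has a $C^1$ boundary. It follows that the wandering exponent is less than one and that every infinite geodesic has a direction. The same holds for first-passage percolation on $\Z^d$ with weights bounded away from zero and infinity, provided that its fluctuations grow at least like some power of the distance.
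\end{abstract}

\section{Introduction}\label{sec:intro}
In long-range percolation \cite{Sch}, any two sites of $\Z^d$ may be joined by a bond, with a probability that decays with their distance. Benjamini and Berger \cite{BB} asked how the graph distance, or chemical distance, compares with the Euclidean one. Berger \cite{Berger} proved that it is at least linear when long bonds are sparse. In that regime large balls of the graph approach a deterministic convex set, the limit shape.

The basic question about a limit shape is whether it has flat pieces or corners. This is one of the oldest problems of first-passage percolation, and much of the theory of geodesics is conditional on its answer (see \cite{ADH}). Here we answer it for long-range percolation, in all dimensions.

\subsection{The model and earlier results}
Let $d\ge2$. For $k\in\Z^d\setminus\{0\}$ let $p_k=p_{-k}\in[0,1]$, and assume that
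\begin{equation}\label{eq:model}
p_k=1\ \text{ if }|k|=1,\qquad
0<\liminf_{|k|\to\infty}|k|^sp_k\le\limsup_{|k|\to\infty}|k|^sp_k<\infty .
\end{equation}
Here $|\cdot|$ is the Euclidean norm. The bonds $\{x,y\}$ are open independently with probabilities $p_{x-y}$, and $D$ is the distance in the graph of open bonds.

The order of $D(0,x)$ is known for every $s$. It is bounded for $s<d$ \cite{BKPS}, of order $\log|x|/\log\log|x|$ for $s=d$ \cite{CGS}, and polylogarithmic for $d<s<2d$ \cite{Biskup}. For $s=2d$ and the standard kernels it is a power of $|x|$ \cite{DS,Bau1}, and the metric has a random scaling limit \cite{DFH}.

For $s>2d$, Berger's lower bound and the subadditive ergodic theorem give a norm $\mu$ on $\R^d$ such that $\E D(0,x)\ge\mu(x)$ and, almost surely,
\begin{equation}\label{eq:shape}
D(0,x)=\mu(x)+o(|x|)\qquad\text{as }|x|\to\infty .
\end{equation}
B\"aumler \cite{Bau2} extended this shape theorem to supercritical models in which nearest neighbor bonds may be missing. The {\bf limit shape} is $\{\mu\le1\}$.

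Convexity is all that follows from general principles, since every symmetric convex body is the limit shape of some stationary model \cite{HM}. Even with independent weights, flat pieces can occur \cite{DL}. Lalley \cite{Lalley} deduced strict convexity from unproved hypotheses on the straightness of geodesics and on limit laws for passage times. There has been recent progress in the plane. The preprint \cite{OAI} gives strict convexity and differentiability for exponential weights on $\Z^2$, and \cite{JRS} gives differentiability for the corner growth model. To our knowledge, strict convexity has not been established for any lattice model with independent bonds in dimension $d\ge3$.

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $d\ge2$ and assume \eqref{eq:model} with $s>2d$. Then the limit shape is strictly convex. More precisely, there are $c>0$ and $q<\infty$ such that
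\begin{equation}\label{eq:uc}
\mu\Big(\frac{x+y}2\Big)\le1-c|x-y|^q\qquad\text{whenever }\mu(x)=\mu(y)=1 .
\end{equation}
Moreover, $\mu$ is continuously differentiable on $\R^d\setminus\{0\}$.
\end{thm}

Newman \cite{Newman} derived statements like the next one from an unproved curvature hypothesis. They are also known in rotation invariant continuum models, where the shape is a ball \cite{HN}.

\begin{thm}\label{thm:geo}
Under the same assumptions there is $\xi<1$ such that the following hold almost surely. For all large $x$, every geodesic from $0$ to $x$ stays within distance $|x|^\xi$ of the segment $[0,x]$. Every infinite geodesic ray has an asymptotic direction. Every direction is the direction of a geodesic ray from $0$.
\end{thm}

The lower bound on $p_k$ is used only once, in Lemma \ref{lem:volume}. As a result, the proof also reduces the classical problem to a lower bound on fluctuations.

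\begin{thm}\label{thm:fpp}
Let $D$ be the first-passage metric on $\Z^d$, $d\ge2$, given by i.i.d.\ nearest neighbor weights in an interval $[1,M]$, and let $\mu$ be its time constant. Suppose that for some $\chi>0$ and all large $x$,
\begin{equation}\label{eq:chi}
\E|D(0,x)-\mu(x)|\ge|x|^\chi .
\end{equation}
Then the conclusions of Theorems \ref{thm:main} and \ref{thm:geo} hold.
\end{thm}

We do not prove \eqref{eq:chi}, so Theorem \ref{thm:fpp} is conditional. Theorems \ref{thm:main} and \ref{thm:geo} are not.

Here is the idea. Fix a supporting hyperplane of the shape, and charge a path only for its time in excess of the corresponding linear function. For each budget $h$, consider a largest convex block inside which one can steer freely at cost $h$. Its volume is at most polynomial in $h$, since otherwise one could steer to long bonds and beat the time constant. If cheap paths leaving the block were often found in thin slabs, then steering would give many independent attempts to find one, and the block could be greatly enlarged. The volume bound forbids this at most scales. At those scales geodesics must therefore wander in every direction of the block. A flat piece of the shape would make the block as wide as it is long. Geodesics would then be crooked at many scales, and their Euclidean length would be superlinear, which it is not.

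Gaining from independent attempts along a flat piece is in the spirit of the Imry--Ma rounding argument \cite{AW}. Accumulating length over scales is the idea of Aizenman and Burchard \cite{AB}. Section \ref{sec:count} is a variant of the greedy lattice animal bound \cite{CGGK}, and Section \ref{sec:geo} follows Alexander \cite{Alex} and Newman \cite{Newman}. The new part of the argument is in Sections \ref{sec:renorm}--\ref{sec:proof}. Section \ref{sec:open} states two open problems.

\section{Counting disjoint paths}\label{sec:count}
We treat the two models together. Bonds carry independent times $\tau(e)\in[1,\infty]$, and a bond is open if its time is finite. Nearest neighbor bonds have time at most $M$. Put $\alpha=s-d$ in the long-range model and $\alpha=d+1$ in the other. Then $\alpha>d$, and a site has an open bond longer than $r$ with probability at most $Cr^{-\alpha}$. The constants $c,C$ depend only on the model, unless stated otherwise.

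Paths are oriented and consist of open bonds. We write $\tau(\gamma)$ for the time of $\gamma$ and $\Delta\gamma$ for its displacement. Its {\bf Euclidean length} is the sum of the lengths of its bonds. Paths are {\bf disjoint} if they share no bond. We use the BK inequality: the probability that several decreasing events occur on disjoint sets of bonds is at most the product of their probabilities (\cite{BK}; see \cite{AGH} for general product spaces).

A {\bf body} is a compact convex set $S=-S\subset\R^d$ with nonempty interior, and $\|\cdot\|_S$ is the norm with unit ball $S$. The Euclidean ball of radius $r$ is $B_r$, and $[x]$ is a lattice point nearest to $x$.

A {\bf marking} is a translation invariant rule that marks certain paths. It may depend only on the path and the times of its bonds, and a marked path must stay marked when these times are lowered. A {\bf score} is a function $Z\ge0$ of paths such that $\{Z>K\}$ is a marking for every $K\ge1$. A list of $k$ disjoint paths with starting points $y_1,\dots,y_k$ is an {\bf $(S,R)$-chain} if
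\[
k\le R\qquad\text{and}\qquad\sum_{i=1}^k\|y_i-y_{i-1}\|_S\le R,\quad\text{where }y_0=0 .
\]
A sublist of an $(S,R)$-chain is again one.

\begin{lemma}\label{lem:count}
Let $S$ be a body.
\begin{enumerate}
\item[(a)] Suppose that the probability that some marked path starts in $S$ is at most $\rho>0$. Then almost surely, for all large $R$, every $(S,R)$-chain has at most $C\rho^{1/d}R$ marked paths. Here $C$ depends only on $d$.
\item[(b)] Suppose that for all $K\ge1$ the probability that some path with $Z>K$ starts in $S$ is at most $A_0K^{-a}$, where $a>d$. Then almost surely, for all large $R$, every $(S,R)$-chain satisfies
\[
\sum_iZ(\gamma_i)1_{\{Z(\gamma_i)>K\}}\le CK^{-\kappa}R\qquad\text{for all }K\ge1 .
\]
Here $C$ and $\kappa>0$ depend only on $d,a,A_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By John's theorem there are linear coordinates in which $S$ lies between the balls of radii $\sqrt d$ and $d$. Tile $\R^d$ by the unit cubes of these coordinates. A cube containing a site $y$ lies in $y+S$, so a marked path starts in it with probability at most $\rho$.

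The starting points of a chain lie in cubes whose indices $z_i\in\Z^d$ satisfy $\sum|z_i-z_{i-1}|_1\le CR$. With $\lambda=k/R$, the number of such sequences of length $k$ is at most $e^{\lambda CR}(1+2/\lambda)^{dk}$. By the BK inequality,
\begin{equation}\label{eq:count}
\prob\big(\text{there is an $(S,R)$-chain of $k$ marked paths}\big)\le\big(C(R/k)^d\rho\big)^k .
\end{equation}
Part (a) follows from Borel--Cantelli.

For (b), put $\kappa=(a-d)/(d+2)$ and $k=\lceil RK^{-1-\kappa}\rceil$. For the marking $\{Z>K\}$ with $K\ge K_0$, the bound \eqref{eq:count} is at most $K^{-\kappa k}$. This is summable over all dyadic $K\ge K_0$ and dyadic $R$. So for large dyadic $R$ and all dyadic $K\ge K_0$, a chain has at most $RK^{-1-\kappa}$ paths with $Z>K$. Now sum over dyadic ranges of $Z$. Scores below $K_0$ contribute at most $K_0R$.
\end{proof}

\begin{lemma}\label{lem:length}
There is $\kappa>0$ such that almost surely, for all large $N$, the following holds. Every geodesic with endpoints in $B_N$ has Euclidean length at most $CN$, and for every $L\ge1$ its bonds longer than $L$ have total length at most $CL^{-\kappa}N$.
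\end{lemma}
\begin{proof}
Use Lemma \ref{lem:count}(b) with $S=[-1,1]^d$, scoring a single bond by its length and all other paths by $0$. If the geodesic has Euclidean length $U$, its bonds form a chain with $R=N+U$. There are at most $CN$ of them, so $U\le CKN+CK^{-\kappa}(N+U)$. Taking $K$ to be a large constant gives $U\le CN$. Taking $K=L$ gives the second statement.
\end{proof}

\section{A renormalization by convex blocks}\label{sec:renorm}
Fix a linear functional $\ell$ whose maximum on the limit shape is $1$, and a vector $v_0$ with $\mu(v_0)=\ell(v_0)=1$. All constants and all limits below are uniform in this choice. The {\bf excess} of a path is
\[
X(\gamma)=\tau(\gamma)-\ell(\Delta\gamma).
\]
It is additive under concatenation.

When $\ell(x)<\ell(y)$, a {\bf bridge} from $x$ to $y$ is a path whose vertices $z$, apart from the first, satisfy $\ell(x)<\ell(z)\le\ell(y)$. Let $Y(x,y)$ be the least excess of a bridge from $x$ to $y$, and let $Y(x,y)=\infty$ if there is none. Then $Y$ satisfies the triangle inequality, and $Y(x,y)\ge D(x,y)-\ell(y-x)$.

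The {\bf level} of a bond is the larger value of $\ell$ at its ends. The variable $Y(x,y)$ depends only on bonds with level in $(\ell(x),\ell(y)]$. Suppose that we travel along bridges, and that each decision to move from $x$ to $y$ depends only on bonds with level in this interval. Then the bonds above our current position have not been examined, so successive moves are independent. We call this the {\bf renewal property}.

Nearest neighbor paths give the deterministic bound
\begin{equation}\label{eq:nn}
Y(x,y)\le C|y-x|\qquad\text{if }\ell(y-x)\ge C .
\end{equation}
To see this, begin and end with a bounded number of steps in the coordinate direction that maximizes $\ell$, and follow a straight segment in between.

By \eqref{eq:nn} we can fix a small $c_0>0$ with the following property. For every large $h$ there is $w\in\Z^d$, of the form $[Cc_0hv_0]$, such that
\begin{equation}\label{eq:w}
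Y(y,y+tw+z)\le th/4\qquad\text{for all $y,z\in\Z^d$, $t\ge1$ with }|z|\le3c_0th .
\end{equation}
From now on $t$ denotes a positive integer and $h$ is large.

\begin{defn}\label{def:block}
A body $S\supseteq B_{c_0h}$ is an {\bf $h$-block} with {\bf drift} $u\in\Z^d$ if for every $t\ge1$,
\begin{equation}\label{eq:block}
\prob\big(Y(y,tu+y')\le th\ \text{ for all }y,y'\in tS\cap\Z^d\big)\ge1-e^{-t}.
\end{equation}
Let $V(h)$ be the supremum of the volumes of $h$-blocks.
\end{defn}

The event in \eqref{eq:block} covers all $y$ and $y'$ at once, so it can be applied to points that depend on the configuration.

We record three consequences of the definition. First, for a positive integer $K$, the body $KS$ is a $Kh$-block with drift $Ku$. Hence
\begin{equation}\label{eq:scale}
V(Kh)\ge K^dV(h).
\end{equation}
Second, bridges increase $\ell$, so taking $y'=-y$ and $t\to\infty$ gives $\max_S\ell\le\ell(u)/2$. Third, taking $y=0$ and $t\to\infty$ and using \eqref{eq:shape} gives $\mu(u+z)\le\ell(u+z)+h$ for $z\in S$. Therefore
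\begin{equation}\label{eq:drift}
\max_S|\ell|\le\ell(u)/2,\qquad S\subseteq B_{C(\ell(u)+h)} .
\end{equation}

\begin{lemma}\label{lem:net}
Let $S\supseteq B_{c_0h}$ be a body and $u\in\Z^d$. Suppose that for each $t$ there is a set $F_t\subset\Z^d$ such that every point of $tS$ is within distance $3c_0th$ of $F_t$, and
\[
\prob\big(Y(z,tu+z')\le th/2\ \text{ for all }z,z'\in F_t\big)\ge1-e^{-t}.
\]
Then $S$ is an $h$-block.
\end{lemma}
\begin{proof}
Given $y,y'\in tS\cap\Z^d$, choose nearby $z,z'\in F_t$. Travel through $y$, $z+tw$, $z'+tw+tu$ and $y'+t(u+2w)$, and use \eqref{eq:w} on the first and last legs. The drift is $u+2w$.
\end{proof}

\begin{lemma}\label{lem:base}
$V(h)/h^d\to\infty$ as $h\to\infty$.
\end{lemma}
\begin{proof}
Let $a=[c_0hv_0/|v_0|]$. We first show that $Y(0,a)^+/h\to0$ in probability. Fix a large integer $Q$ and put $a_j=[ja/Q]$. By \eqref{eq:shape}, with probability tending to one, every geodesic from $a_j$ to $a_{j+1}$, $0\le j<Q$, has excess $o(h)$ and stays within $Ch/Q$ of $a_j$. For a suitable constant $C'$, those with $C'\le j<Q-C'$ lie in $\{0<\ell<\ell(a)\}$. Completing them at both ends by \eqref{eq:nn} gives a bridge of excess at most $Ch/Q+o(h)$.

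Now fix an integer $k$, and take
\[
S=[-ka,ka]+B_{c_0h},\qquad u=3ka,\qquad F_t=\{ja:|j|\le kt\}.
\]
For $z,z'\in F_t$,
\[
Y(z,tu+z')\le\sum_{j=-kt}^{4kt-1}Y(ja,(j+1)a)^+ .
\]
The summands are i.i.d.\ and at most $Ch$, so $\E\exp(4Y(0,a)^+/h)\to1$. The sum exceeds $th/2$ with probability at most $e^{-2t}(1+o(1))^{5kt}$. For large $h$ this is at most $e^{-t}$ for all $t$. By Lemma \ref{lem:net}, $V(h)\ge ckh^d$ for large $h$, and $k$ is arbitrary.
\end{proof}

A block is unlikely to contain a path of very negative excess, because we could steer to it.

\begin{lemma}\label{lem:neg}
There is a constant $C_1$ with the following property. Let $S$ be an $h$-block with drift $u$, and let $x\in\Z^d$ satisfy $0\le\ell(x)\le\ell(u)$. Then the probability that $S\cup(x+S)$ contains a path from $S$ to $x+S$ of excess at most $-C_1h$ is at most $4/5$.
\end{lemma}
\begin{proof}
Suppose not. Translate the event by $u$, and use \eqref{eq:block} with $t=1$ twice: from $0$ to the start of the path, and from its end to $2u+x$. By \eqref{eq:drift} the concatenation is a bridge. Thus
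\[
\prob\big(Y(0,2u+x)\le(2-C_1)h\big)\ge4/5-2/e>1/20 .
\]
Travel as follows. From $y$, move to $y+2u+x$ if $Y(y,y+2u+x)\le(2-C_1)h$. Otherwise move to $y+tu$, for the least $t\ge3$ with $Y(y,y+tu)\le th$.

Since $\ell(2u+x)\le3\ell(u)$, the renewal property applies and the moves are i.i.d. Their displacements are integrable. The bound on the excess of a move has mean at most $(2-C_1)h/20+Ch$, which is negative for large $C_1$. By the law of large numbers, the successive positions $y_k$ satisfy
\[
\limsup_k\frac{D(0,y_k)-\ell(y_k)}{|y_k|}<0 .
\]
This contradicts \eqref{eq:shape}, because $\ell\le\mu$.
\end{proof}

\begin{lemma}\label{lem:volume}
There is $A<\infty$ such that $V(h)\le Ch^A$. In the long-range model one may take $A=\alpha$.
\end{lemma}
\begin{proof}
Let $S$ be an $h$-block with drift $u$.

In the long-range model, choose $x=[Chv_0]$ such that $\ell\ge C_1h+1$ on $x+B_{c_0h/2}$. If $\ell(u)<\ell(x)$, then $\vol S\le Ch^d$ by \eqref{eq:drift}. Otherwise consider the bonds $\{y,y+k\}$ with $y\in S/2$ and $k\in x+B_{c_0h/2}$. There are at least $ch^d\vol S$ of them, and each is open with probability at least $ch^{-s}$. An open one is a path as in Lemma \ref{lem:neg}. Hence $\exp(-ch^{d-s}\vol S)\ge1/5$, as required.

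In the model of Theorem \ref{thm:fpp}, take $t=\lceil\log|u|\rceil$ and $x=tu$. Since $\E D(0,x)\ge\mu(x)\ge\ell(x)$,
\[
\E|D(0,x)-\mu(x)|\le2\,\E\big(D(0,x)-\ell(x)\big)^+\le2th+Ct|u|e^{-t}\le Cth .
\]
By \eqref{eq:chi}, $|u|\le Ch^{2/\chi}$. Now use \eqref{eq:drift}.
\end{proof}

It follows that in both models, for every $h$-block $S$ and every $K\ge c_0$,
\begin{equation}\label{eq:long}
\vol S\cdot\prob(0\text{ has an open bond longer than }Kh)\le CK^{-\alpha}.
\end{equation}
Since $S$ contains a large ball, $\vol S$ is comparable to the number of sites in $S$.

We now show how to enlarge a block. Given an $h$-block $S$ with drift $u$, call $x\in\Z^d$ {\bf available} if
\begin{equation}\label{eq:avail}
\prob\big(Y(0,2tu+x)>3th\big)\le30e^{-t}\qquad\text{for all }t\ge1 .
\end{equation}

\begin{lemma}\label{lem:extend}
There is an integer constant $C_2$ with the following property. Let $S_0=S$ be an $h$-block, and let $x_1,\dots,x_J$ be available for it. Put $S_j=S_{j-1}+[-x_j,x_j]$, and suppose that $3\le\|x_j\|_{S_{j-1}}\le4$ for every $j$. Then
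\[
V(C_2J^2h)\ge3^J\vol S .
\]
\end{lemma}
\begin{proof}
The body $S_j$ contains three disjoint translates of $S_{j-1}$, so $\vol S_J\ge3^J\vol S$. We show that $S_J$ lies in a $C_2J^2h$-block.

Let $F_t=(t+1)S_J\cap\Z^d$ and $b=4Jt$. A point of $rS_j$ differs from a point of $(r+2)S_{j-1}$ by $kx_j$, for an integer $k$ with $|k|\le r+\frac12$. Iterating, every $y\in F_t$ can be written as
\[
y=\sum_jk_jx_j+y_0,\qquad k_j\in\Z,\quad|k_j|\le b,\quad y_0\in bS\cap\Z^d .
\]
Write $y'\in F_t$ in the same way, with $k_j'$ and $y_0'$. Let $T=C_3J^2t$, where $C_3$ is a large integer. We travel from $y$ in three stages.
\begin{enumerate}
\item Go to $\sum_jk_jx_j+Tu$, using \eqref{eq:block} with parameter $T$.
\item For each $j$, make $2b+k_j'-k_j$ moves of type $j$. Such a move goes from the current point $z$ to $z+2\sigma u+x_j$, where $\sigma\ge1$ is the least integer with $Y(z,z+2\sigma u+x_j)\le3\sigma h$. Let $\Sigma$ be the sum of all the $\sigma$'s. This stage fails if $\Sigma>T$.
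\item Use \eqref{eq:block} with parameter $3T-2\Sigma\in[T,3T]$ to advance by $(3T-2\Sigma)u+y_0'$.
\end{enumerate}
If no stage fails, we reach $y'+tu^*$ with excess at most $7Th$, where
\[
u^*=4C_3J^2u+8J\sum_jx_j .
\]

Fix the integers $k_j,k_j'$. The first stage works for all $y_0$, except with probability $e^{-T}$. The second stage has at most $16J^2t$ moves. The $\sigma$'s are independent by the renewal property, and $\E e^{\sigma/2}\le C$ by \eqref{eq:avail}. So for large $C_3$ this stage fails with probability at most $e^{-T/4}$. A union bound over the values of $\Sigma$ shows that the third stage works for all $y_0'$, except with probability $2e^{-T}$.

There are $(2b+1)^{2J}\le e^{16J^2t}$ choices of the integers, so for large $C_3$ the total probability of failure is at most $e^{-t}$. Put $C_2=14C_3$ and $h'=C_2J^2h$. By Lemma \ref{lem:net}, $S_J+B_{c_0h'}$ is an $h'$-block.
\end{proof}

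The gain in volume is exponential in $J$, while the cost is polynomial. Fix $J$ so large that $\Lambda=C_2J^2$ satisfies $\Lambda^A\le2^{J/10}$. From now on constants may depend on $J$. Let $h_i=\Lambda^ih_0$, with $h_0$ a large constant. Call the index $i$ {\bf good} if
\[
V(h_{i+1})<2^JV(h_i).
\]
By \eqref{eq:scale} and Lemma \ref{lem:volume},
\begin{equation}\label{eq:good}
\#\{i<I:i\text{ is not good}\}\le I/10+C .
\end{equation}

For every good $i$, fix an $h_i$-block $S$ with $\vol S\ge\frac23V(h_i)$, and a drift $u$ for it. Add available vectors as in Lemma \ref{lem:extend} for as long as possible. Since $i$ is good, this stops after fewer than $J$ additions. We obtain a body $S'$ such that
\begin{equation}\label{eq:sat}
S\subseteq S'\subseteq5^JS,\qquad\text{and no available $x$ has }3\le\|x\|_{S'}\le4 .
\end{equation}
Let $n=\max_{z\in S}|z|$ be the {\bf radius} of $S$. Lemmas \ref{lem:base} and \ref{lem:volume} and \eqref{eq:drift} give, with $h=h_i$,
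\begin{equation}\label{eq:radius}
n\le Ch^A,\qquad n/h\to\infty,\qquad\ell(u)/h\to\infty\qquad(i\to\infty).
\end{equation}

\section{Paths inside one block}\label{sec:inside}
In this section and the next, $i$ is a large good index and $h,S,u,S',n$ are as above.

Call a self-avoiding path starting at $y$ {\bf short} if all its vertices, except perhaps the last, lie in $y+6S'$. For a short path $\gamma$, let $Z(\gamma)$ be the least $K\ge1$ such that every bond of $\gamma$ has length at most $Kh$ and every subpath has excess at least $-Kh$. For other paths put $Z=0$. This is a score. For a short path,
\begin{equation}\label{eq:diam}
\text{the $\|\cdot\|_S$-diameter of $\gamma$ is at most }CZ(\gamma).
\end{equation}

\begin{lemma}\label{lem:tail}
There is a constant $a>d$ such that, for all $K\ge1$, the probability that a path with $Z>K$ starts in $S$ is at most $CK^{-a}$.
\end{lemma}
\begin{proof}
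Choose $\theta<1$ with $a=\theta\alpha>d$. We may assume that $K$ is large. All vertices of the path but the last lie in $LS$, where $L=1+6\cdot5^J$. By \eqref{eq:long}, an open bond longer than $K^\theta h$ touches $LS$ with probability at most $CK^{-a}$.

Suppose there is no such bond. Then every bond of the path has excess at least $-CK^\theta h$, and some subpath has excess less than $-Kh$. Remove the last bond of this subpath, and cut it each time the excess since the previous cut reaches $-C_1Lh$. This gives at least $cK^{1-\theta}$ disjoint paths in $LS$, each of excess at most $-C_1Lh$. Apply Lemma \ref{lem:neg} to the $Lh$-block $LS$ with $x=0$. By the BK inequality, the probability of finding these paths is at most $(4/5)^{cK^{1-\theta}}$.
\end{proof}

A path from $y$ to $y'$ is a {\bf cheap step} if it lies in $y+4S'$, ends outside $y+3S'$, has excess at most $h$, and all its vertices $z$ satisfy
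\begin{equation}\label{eq:forward}
\ell(y)-\ell(u)/2<\ell(z)<\ell(y')+\ell(u)/2 .
\end{equation}
A {\bf shortcut} is a cheap step or a single open bond longer than $c_0h$. An {\bf $\eps$-slab} is a set $\{z:|\pi(z)-r|\le\eps\}$, where $r\in\R$ and $\pi$ is a linear functional with $\max_S\pi=1$.

\begin{lemma}\label{lem:flat}
Let $L\ge1$ and $0<\eps<1/3$, and let $h$ be large depending on $\eps$. The probability that there exist an $\eps$-slab $H$ and $d+2$ disjoint shortcuts in $H\cap LS$ is at most $C(L)\eps$.
\end{lemma}
\begin{proof}
We first treat a single slab.

\begin{claim}\label{cl:slab}
Let $0<\eps<1$, let $h$ be large depending on $\eps$, and let $H$ be a fixed $\eps$-slab. The probability that $H$ contains a shortcut starting in $S$ is at most $C\eps$.
\end{claim}
\begin{proof}
Let $\pi$ define $H$, and choose $z_0\in S$ with $\pi(z_0)=1$. Put $a_j=[4\eps jz_0]$ for $j\ge0$. Since $|\pi(z)|\le|z|/(c_0h)$, rounding changes $\pi$ by at most $\eps/2$. So the slabs $a_j+H$ are disjoint. For $t\ge4$, at least $(t-3)/(4\eps)$ of the $a_j$ lie in $(t-2)S$.

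Taking $t=4$ shows that $3S$ contains at least $1/(4\eps)$ disjoint lattice translates of $H\cap S$. Hence $H\cap S$ has at most $C\eps\vol S$ sites, and \eqref{eq:long} gives the required bound for long bonds.

For cheap steps, cover the sites of $4S'\setminus3S'$ by at most $C$ sets $x+S$, where each $x$ is itself a site of $4S'\setminus3S'$. A maximal $\|\cdot\|_S$-separated set gives such a cover. Fix one $x$. Let $\rho$ be the probability that $H$ contains a cheap step that starts in $S$ and has displacement in $x+S$. It suffices to show that $\rho<4\eps$.

Suppose that $\rho\ge4\eps$, and let $t\ge4$. The translates of this event by the vectors $tu+a_j$ are independent. So, except with probability
\[
(1-\rho)^{(t-3)/(4\eps)}\le e^{3-t},
\]
there is a cheap step from some $y\in tu+tS$ to some $y'\in tu+x+tS$. By \eqref{eq:block}, except with probability $2e^{-t}$, there are bridges of excess at most $th$ from $0$ to $y$ and from $y'$ to $2tu+x$.

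By \eqref{eq:drift}, $\ell(y)\ge\ell(u)/2$ and $\ell(y')\le\ell(2tu+x)-\ell(u)/2$. So by \eqref{eq:forward} the concatenation of the three paths is a bridge. Its excess is at most $3th$. This proves \eqref{eq:avail} for $t\ge4$, and \eqref{eq:avail} is vacuous for $t\le3$. Thus $x$ is available, contrary to \eqref{eq:sat}.
\end{proof}

Replace $\pi$ by a point of an $\eps/L$-net of the dual unit sphere, and $r$ by a multiple of $\eps$. This gives a deterministic family of at most $C(L)\eps^{-d-1}$ slabs, each a $3\eps$-slab, such that every set $H\cap LS$ lies in one of them. Cover the sites of $LS$ by $C(L)$ lattice translates of $S$. By Claim \ref{cl:slab} and the BK inequality, the probability in the lemma is at most
\[
C(L)\eps^{-d-1}\big(C(L)\eps\big)^{d+2}.\qedhere
\]
\end{proof}

\section{Geodesics through many blocks}\label{sec:through}
The {\bf oscillation} of a function on a path is the difference between its largest and smallest values at the vertices.

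\begin{prop}\label{prop:fill}
There are constants $c_1,c,C>0$ such that the following holds for all large good $i$. Let $v\in\R^d$ satisfy $\ell(v)=1$ and $\mu(v)\le1+c_1h/n$. Then
\begin{enumerate}
\item[(i)] $\|v\|_S\le C/n$.
\end{enumerate}
Moreover, almost surely, for all large $N$, every geodesic $\gamma$ from $0$ to $[Nv]$ has the following two properties.
\begin{enumerate}
\item[(ii)] Any disjoint subpaths $\eta_1,\dots,\eta_k$ of $\gamma$ satisfy
\[
\sum_{j=1}^k\Big(\|\Delta\eta_j\|_S+\frac{|X(\eta_j)|}h\Big)\le C\Big(k+\frac Nn\Big).
\]
\item[(iii)] There are at least $cN/n$ disjoint subpaths of $\gamma$ of $\|\cdot\|_S$-diameter at most $C$, on each of which every linear functional $\pi$ has oscillation at least $c\max_S\pi$.
\end{enumerate}
\end{prop}

We call the subpaths in (iii) {\bf full}.

\begin{proof}
Consider any cutting of $\gamma$ into $m'$ short paths, with scores $Z_j$. By \eqref{eq:diam} they form an $(S,R)$-chain with $R=C\sum Z_j$, and $R\ge\|[Nv]\|_S\ge cN/n$. For large $N$, Lemmas \ref{lem:count}(b) and \ref{lem:tail} give
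\[
\sum_jZ_j1_{\{Z_j>K\}}\le CK^{-\kappa}\sum_jZ_j
\]
for a constant $\kappa>0$. Taking $K$ to be a large constant gives $\sum Z_j\le Cm'$. Therefore
\begin{equation}\label{eq:ui}
cN/n\le\sum_jZ_j\le Cm',\qquad
\sum_jZ_j1_{\{Z_j>K\}}\le CK^{-\kappa}m'\quad(K\ge1).
\end{equation}

Now cut $\gamma$ into {\bf pieces}: a piece that starts at $y$ ends at the first vertex outside $y+3S'$, or at the end of $\gamma$. The pieces and all their subpaths are short. Let $m$ be the number of pieces. By \eqref{eq:ui}, $m\ge cN/n$. So if $c_1$ is small, \eqref{eq:shape} gives
\begin{equation}\label{eq:total}
X(\gamma)=N(\mu(v)-1)+o(N)\le mh/8 .
\end{equation}

We first show that many pieces have small excess. Choose a constant $K$ for which the last sum in \eqref{eq:ui} is at most $m/8$. If $m_0$ pieces have excess at most $h$, then
\[
mh/8\ge X(\gamma)\ge(m-m_0)h-m_0Kh-mh/8 .
\]
Hence $m_0\ge\delta m$, where $\delta=3/(4K+4)$.

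Divide the pieces into consecutive groups of $b=\lceil4(d+2)/\delta\rceil$, leaving out the last piece and any incomplete group. Groups with fewer than $d+2$ pieces of excess at most $h$ account for at most $\delta m/4$ such pieces. So for large $N$, at least $\delta m/(2b)$ groups have $d+2$ or more. We keep only these groups.

By \eqref{eq:ui} there is a constant $K'$ such that at most $\delta m/(8b)$ pieces have score above $K'$. Discard the groups that contain one. By \eqref{eq:diam}, the remaining groups have $\|\cdot\|_S$-diameter at most a constant $L$.

Consider a piece from $y$ to $y'$ with excess at most $h$ and score at most $K'$, and a vertex $z$ on it. The part before $z$ has excess at least $\ell(y)-\ell(z)$, and the part after $z$ has excess at least $-K'h$. Hence $\ell(y)-\ell(z)\le(K'+1)h$. In the same way, $\ell(z)-\ell(y')\le(K'+1)h$. For large $i$ this implies \eqref{eq:forward}, by \eqref{eq:radius}. If the last bond of the piece has length at most $c_0h$, then the piece lies in $y+4S'$ and is a cheap step. Otherwise that bond is a shortcut. So each remaining group contains $d+2$ disjoint shortcuts.

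Mark a path if it has $\|\cdot\|_S$-diameter at most $L$, lies in an $\eps$-slab, and contains $d+2$ disjoint shortcuts. By Lemma \ref{lem:flat}, a marked path starts in $S$ with probability at most $C(L)\eps$. The groups form an $(S,Cm)$-chain. So by Lemma \ref{lem:count}(a), if $\eps$ is a small enough constant, at most $\delta m/(8b)$ groups are marked.

We are left with at least $\delta m/(4b)$ groups that have diameter at most $L$ and lie in no $\eps$-slab. On each of them, every $\pi$ has oscillation at least $2\eps\max_S\pi$. This proves (iii).

Take $\pi$ of Euclidean norm one with $\max_S\pi=n$. Each of these groups then has Euclidean length at least $2\eps n$. By Lemma \ref{lem:length},
\begin{equation}\label{eq:m}
m\le CN/n .
\end{equation}
Since $\|[Nv]\|_S\le C\sum Z_j\le Cm$, part (i) follows.

For (ii), cut the pieces further at the endpoints of the $\eta_j$. This gives $m'\le m+2k$ short paths. By \eqref{eq:ui}, the $\|\cdot\|_S$-norms of their displacements sum to at most $Cm'$, and the negative parts of their excesses sum to at most $Cm'h$. By \eqref{eq:total}, the positive parts also sum to at most $Cm'h$. The triangle inequality and \eqref{eq:m} give (ii).
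\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
This section and the next apply to both models, so together they also prove Theorem \ref{thm:fpp}. From here on, $S_i$ denotes the block fixed at the good index $i$, and $n_i$ is its radius. Strict convexity follows from the next lemma.

\begin{lemma}\label{lem:cap}
There are constants $C$ and $q\ge1$ such that, if $\ell(v)=1$ and $\mu(v)\le1+g$ with $0<g\le1$, then $|v-v_0|\le Cg^{1/q}$.
\end{lemma}
\begin{proof}
Write $z^\perp=z-\ell(z)v_0$, and define the angular width of $S_i$ by
\[
W_i=\max_{z\in S_i}|z^\perp|/n_i\le C .
\]
Let $\gamma$ be a geodesic from $0$ to $[Nv_0]$. Proposition \ref{prop:fill} applies to $\gamma$ at every large good index. We use finitely many indices at a time, and take $N$ large.

First we show that the radii grow. Let $j<i$ be large good indices. In each full subpath at index $i$, take a subpath whose displacement realizes its $\|\cdot\|_{S_j}$-diameter. By (ii) at index $j$, one of these diameters is at most $C(1+n_i/n_j)$. Then (iii) gives
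\[
\max_{S_i}\pi\le C(1+n_i/n_j)\max_{S_j}\pi\qquad\text{for every }\pi ,
\]
that is, $S_i\subseteq C(1+n_i/n_j)S_j$. Comparing volumes and using \eqref{eq:scale}, we get $1+n_i/n_j\ge c\Lambda^{i-j}$.

By this and \eqref{eq:good}, there is a set $\mathcal I$ of large good indices with two properties. It has at least $cI-C$ elements below any $I$, and the radii at consecutive elements increase by a factor of at least $10$.

\begin{claim}\label{cl:width}
For every $\omega>0$, at most $C$ indices $i\in\mathcal I$ have $\omega\le W_i\le2\omega$.
\end{claim}
\begin{proof}
Let $i_1<\dots<i_k$ be such indices. Give $\R^d$ the inner product with norm
\[
\varphi(z)=\big(\ell(z)^2+|z^\perp|^2/\omega^2\big)^{1/2}.
\]
Let $i$ be one of the indices. Then $\varphi\le Cn_i$ on $S_i$. By (i), $S_i$ contains $cn_iv_0$. It also contains a point $z_0$ with $|z_0^\perp|\ge\omega n_i$, and so by convexity it contains $cz_0^\perp$. The vectors $v_0$ and $z_0^\perp$ are $\varphi$-orthogonal. Hence $S_i$ contains a two-dimensional $\varphi$-disc of radius $cn_i$.

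Consider a full subpath at index $i$, from $y$ to $y'$. In the plane of the disc, choose a $\varphi$-unit vector orthogonal to $y'-y$, and let $\pi$ be the inner product with it. Then $\max_{S_i}\pi\ge cn_i$. By (iii), the subpath has a vertex $z$ with $|\pi(z-y)|\ge cn_i$, and its $\varphi$-diameter is at most $Cn_i$. By Pythagoras' theorem,
\begin{equation}\label{eq:bend}
\varphi(z-y)+\varphi(y'-z)-\varphi(y'-y)\ge cn_i .
\end{equation}

We inscribe a polygon in $\gamma$. Start with the two endpoints, and treat the indices in the order $i_k,\dots,i_1$. At index $i$, take $\lceil cN/n_i\rceil$ full subpaths, with $c$ as in (iii). Discard those whose interior already contains a vertex of the polygon. For each of the others, add its three points $y,z,y'$ to the polygon.

The polygon had at most $cN/(3n_i)+3k+2$ vertices before this step, because the radii differ by factors of at least $10$. So for large $N$, at least half of the subpaths are kept. By \eqref{eq:bend} and the triangle inequality, the step increases the $\varphi$-length of the polygon by at least a constant times $N$.

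The final polygon thus has $\varphi$-length at least $ckN$. It has at most $CN/n_{i_1}$ sides, and $\varphi\le Cn_{i_1}\|\cdot\|_{S_{i_1}}$. By (ii) at index $i_1$, its $\varphi$-length is at most $CN$. Hence $k\le C$.
\end{proof}

By Claim \ref{cl:width}, for all large $I$ there is $i\in\mathcal I$ with $i\le I$ and $W_i\le C2^{-cI}$. We may assume that $g$ is small. By \eqref{eq:radius}, we can choose $I\ge c\log(1/g)$ such that $g\le c_1h_i/n_i$ for all good $i\le I$. Part (i), applied to $v$, gives $cn_iv\in S_i$. Therefore
\[
|v-v_0|=|v^\perp|\le CW_i\le Cg^{1/q}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu(x)=\mu(y)=1$ and $\mu((x+y)/2)=1-\delta$. We may assume that $\delta\le1/4$. Choose $\ell$ with $\ell(x+y)=\mu(x+y)$. Then $\ell(x)$ and $\ell(y)$ lie in $[1-2\delta,1]$. Apply Lemma \ref{lem:cap} to $x/\ell(x)$ and $y/\ell(y)$ with $g=4\delta$, or with $g\to0$ if $\delta=0$. This gives $|x-y|\le C\delta^{1/q}$, which is \eqref{eq:uc}.

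Now suppose that $\mu$ is not differentiable at some $v_0$ with $\mu(v_0)=1$. The linear functionals $\ell\le\mu$ with $\ell(v_0)=1$ then form a compact convex set with more than one point. Intersect this set with a line to obtain a maximal segment $[\ell,\tilde\ell\,]$ with $\pi=\tilde\ell-\ell\ne0$. Note that $\pi(v_0)=0$.

By \eqref{eq:good}, infinitely many indices are good for both $\ell$ and $\tilde\ell$. We mark the objects belonging to $\tilde\ell$ with a tilde. After exchanging the two functionals if necessary, $n_i\le\tilde n_i$ for infinitely many of these indices. Fix a large one, and let $\gamma$ be a geodesic from $0$ to $[Nv_0]$.

By (iii) for $\ell$, there are $k\ge cN/n_i$ disjoint subpaths $\eta_j$ of $\gamma$ with $|\pi(\Delta\eta_j)|\ge c\max_{S_i}\pi$. On the other hand, $\pi(\Delta\eta)=X(\eta)-\tilde X(\eta)$ for every path $\eta$. Applying (ii) for both functionals,
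\[
\sum_j|\pi(\Delta\eta_j)|\le Ch_i\big(k+N/n_i+N/\tilde n_i\big)\le Ch_ik .
\]
Hence $\max_{S_i}\pi\le Ch_i$. Put $g_i=c_1h_i/n_i$. By (i), there is a constant $C_4$ such that
\begin{equation}\label{eq:corner}
|\pi(v)|\le C_4g_i\qquad\text{whenever }\ell(v)=1\text{ and }\mu(v)\le1+g_i .
\end{equation}

Along our sequence of indices, $g_i\to0$ by \eqref{eq:radius}. Let $\ell(v)=1$ and $g=\mu(v)-1$. If $g=0$, then \eqref{eq:corner} gives $\pi(v)=0$. If $g>0$, take $g_i\le g$ and apply \eqref{eq:corner} to $v_0+(g_i/g)(v-v_0)$. In both cases $|\pi(v)|\le C_4g$.

By homogeneity, $\ell-\pi/C_4\le\mu$ on the half-space $\{\ell>0\}$, with equality at its interior point $v_0$. By convexity, the inequality holds on all of $\R^d$. This contradicts the maximality of the segment. So $\mu$ is differentiable away from $0$, and since it is convex, its gradient is continuous there.
\end{proof}

\section{Proof of Theorem \ref{thm:geo}}\label{sec:geo}
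We need a polynomial rate in \eqref{eq:shape}. We obtain one by a simple form of Alexander's method \cite{Alex}.

\begin{lemma}\label{lem:rate}
There is $\eta>0$ such that almost surely, for all large $N$,
\[
|D(x,y)-\mu(y-x)|\le N^{1-\eta}\qquad\text{for all sites }x,y\in B_N .
\]
\end{lemma}
\begin{proof}
Let $D_L$ be the metric that uses only bonds of length at most $L$. For $|x|\le r$, an optimal path for $D_L(0,x)$ has at most $Cr$ bonds. If the configuration is changed and $j$ of these bonds are affected, then $D_L(0,x)$ increases by at most $CLj$, since each can be replaced by a nearest neighbor path. Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Tal} therefore gives, for all $b$ and $\lambda>0$,
\[
\prob\big(D_L(0,x)\le b\big)\,\prob\big(D_L(0,x)\ge b+\lambda\big)\le\exp\big(-c\lambda^2/(L^2r)\big),
\]
and hence
\begin{equation}\label{eq:conc}
\prob\big(|D_L(0,x)-\E D_L(0,x)|>\lambda\big)\le C\exp\big(-c\lambda^2/(L^2r)\big).
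\end{equation}

Fix a large $r$ and put $L=r^{1/8}$. Mark a path if its bonds have length at most $L$, its displacement $x$ has $|x|\le r$, and its time is less than $\E D_L(0,x)-r^{3/4}$. By \eqref{eq:conc}, a marked path starts in $[-1,1]^d$ with probability at most $Cr^d\exp(-cr^{1/4})$.

Let $|v|=1$, and take a geodesic from $0$ to $[Nv]$ with $N\to\infty$. Replace its bonds longer than $L$ by nearest neighbor paths, and erase loops. By Lemma \ref{lem:length}, the new path has Euclidean length at most $CN$ and time at most $N(\mu(v)+CL^{-\kappa})$. Cut it into at most $CN/r$ parts of Euclidean length at most $r$, with displacements $x_j$. By Lemma \ref{lem:count}(a), at most $N/r^2$ parts are marked. Therefore
\[
\sum_j\E D_L(0,x_j)\le N\big(\mu(v)+Cr^{-c}\big).
\]

Divide by $N$ and pass to a subsequential limit. We find coefficients $a_x\ge0$, $0<|x|\le r$, with
\[
v=\sum_xa_xx,\qquad\sum_xa_x\E D_L(0,x)\le\mu(v)+Cr^{-c}.
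\]
By Carath\'eodory's theorem, we may assume that at most $d+1$ of them are nonzero. For a site $y=|y|v$, use the displacement $x$ exactly $\lfloor|y|a_x\rfloor$ times and finish with a nearest neighbor path. Subadditivity gives
\[
\mu(y)\le\E D_L(0,y)\le\mu(y)+C|y|r^{-c}+Cr .
\]

Finally take $r=N^{1/2}$, so that $L=N^{1/16}$. Apply \eqref{eq:conc} at distances up to $2N$, with $\lambda=N^{3/4}$. A union bound and Borel--Cantelli give the assertion for $D_L$. By Lemma \ref{lem:length}, $0\le D_L-D\le CL^{-\kappa}N$ for pairs of sites in $B_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
Let $N=|x|$ be large, and let $z$ lie on a geodesic from $0$ to $x$. Take $v_0=x/\mu(x)$ and a corresponding $\ell$. By Lemmas \ref{lem:length} and \ref{lem:rate}, $|z|\le CN$ and
\[
\big(\mu(z)-\ell(z)\big)+\big(\mu(x-z)-\ell(x-z)\big)\le CN^{1-\eta}.
\]
Both terms are nonnegative. If $\ell(z)$ or $\ell(x-z)$ is at most $N^{1-\eta/2}$, then $z$ is within $CN^{1-\eta/2}$ of $0$ or of $x$. Otherwise $\ell(z)v_0\in[0,x]$, and Lemma \ref{lem:cap}, applied to $z/\ell(z)$, gives
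\[
|z-\ell(z)v_0|\le CN^{1-\eta/(2q)}.
\]
This proves the first statement.

In particular, if $|z|\ge|x|/4$, the angle between $z$ and $x$ is at most $C|z|^{\xi-1}$. Suppose that $|z|<|x|/4$. The bonds of the geodesic have length $o(|x|)$ by Lemma \ref{lem:length}, so between $z$ and $x$ it has a vertex $x'$ with $|x|/4\le|x'|\le|x|/2$. Repeat the argument with $x'$ in place of $x$, and sum a geometric series. We find that whenever $z$ is large and lies on a geodesic from $0$ to $x$,
\begin{equation}\label{eq:angle}
\Big|\frac z{|z|}-\frac x{|x|}\Big|\le C|z|^{\xi-1}.
\end{equation}

So every geodesic ray from $0$ has a direction, and by translation invariance the same holds from every site. Given a unit vector $v$, the geodesics from $0$ to $[Nv]$ have a subsequential limit, because the graph is locally finite. By \eqref{eq:angle}, this limit has direction $v$.
\end{proof}

\section{Two open problems}\label{sec:open}
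Our exponent $q$ is very large. The expected value corresponds to a shape with curvature bounded below.

\begin{conjecture}
Under the assumptions of Theorem \ref{thm:main}, inequality \eqref{eq:uc} holds with $q=2$.
\end{conjecture}

The nearest neighbor bonds allowed us to start a bridge at every site. We do not expect the result to depend on them.

\begin{conjecture}
Theorem \ref{thm:main} holds for the limit shape of \cite{Bau2} in every supercritical model with $p_k$ of order $|k|^{-s}$, $s>2d$.
\end{conjecture}

\end{document}
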